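\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation*}{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[O-minimality of transition maps]{O-minimality of the transition maps of planar analytic vector fields}
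\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a generalized quasianalytic class $\cA$ such that the o-minimal structure $\R_{\cA,\exp}$ defines the transition maps at all elementary singularities of all real analytic planar vector fields, including resonant saddles and semi-hyperbolic singularities. The class is cut out by a derivation, which we obtain from the transasymptotic expansions of certain complex-valued germs. We deduce that the first return maps of polycycles lie in a single Hardy field, and we obtain uniform finiteness results for equations involving transition maps. In particular, this gives a new proof that limit cycles do not accumulate on a polycycle.
\end{abstract}

\maketitle

\section{Introduction}

Given a real analytic planar vector field and a hyperbolic sector at one of its singularities, the trajectories crossing the sector define a \emph{transition map} between two transversals. After desingularization, the first return map of a polycycle is a composition of transition maps at \emph{elementary} singularities. These are of three kinds: non-resonant saddles, resonant saddles and semi-hyperbolic singularities. Dulac's problem \cite{Dul} amounts to showing that the isolated fixed points of such a composition do not accumulate at the origin. Solutions were given in the monographs of \'Ecalle \cite{Eca} and Ilyashenko \cite{Ily91}; a step in the latter has been questioned by Yeung \cite{Yeu}.

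Our Main Theorem (Section \ref{sec:main}) says that all these transition maps are definable in one o-minimal structure. The structure has the form $\R_{\cA,\exp}$, where $\R_{\cA}$ is polynomially bounded and is generated by a generalized quasianalytic class $\cA$. Non-accumulation concerns one equation in one variable. O-minimality gives finiteness, uniformly in parameters, for all systems of equations and inequalities built from transition maps (see Section \ref{sec:app}).

The o-minimal approach to limit cycles \cite{KRS,Spe,GKS} (see also \cite{H16}) leads to two questions:
\begin{enumerate}
\item Do the transition maps at all hyperbolic saddles, resonant or not, generate an o-minimal structure?
\item Does this remain true if semi-hyperbolic singularities are allowed?
\end{enumerate}
Moussu and Roche \cite{MoR} applied Khovanskii's theory to polycycles whose singularities are analytically normalizable. The closest result to ours is due to Kaiser, Rolin and Speissegger \cite{KRS}, who proved o-minimality for non-resonant saddles. For general saddles, Speissegger \cite{Spe} and Galal, Kaiser and Speissegger \cite{GKS} constructed Hardy fields containing the transition maps. The structures of \cite{DS,RSS23} contain sums of divergent series, but require summability in the positive real direction. For the normalizing series of resonant saddles and semi-hyperbolic singularities, this direction is in general singular. To our knowledge, both questions have remained open. We answer them positively.

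\medskip

The proof starts from the idea behind the Embedding Theorem of Rolin, Servi and Speissegger \cite{RSS24}: evaluating a quasianalytic class at monomials produces germs which embed into a Hahn field, and each germ is asymptotic to the leading term of its series. They use this to study structures already known to be o-minimal. We use it to construct one.

Sums taken on one side of a singular direction belong to a quasianalytic class $\cL$, which also contains the non-resonant transition maps. These sums are complex-valued, and their imaginary parts can be flat, so taking real and imaginary parts destroys quasianalyticity. We evaluate $\cL$ at exponential monomials and obtain germs with unique expansions $\sum f_qe^{-q}$ (Theorem \ref{thm:embedding}). Uniqueness allows us to define a derivation on germs by
\[
\nabla\Big(\sum f_qe^{-q}\Big)=\sum q\,f_qe^{-q}.
\]
Call a real germ $f$ \emph{balanced} if $\nabla f$ is purely imaginary. A nonzero flat germ satisfies $\nabla f\sim qf$ with $q>0$, so it is not balanced. Hence the balanced germs form a \emph{real} quasianalytic class. We define $\cA$ by requiring functions to be balanced along arcs, and obtain o-minimality from the theorems of Rolin and Servi \cite{RS} and van den Dries and Speissegger \cite{DS}.

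Several other ideas are borrowed. Averaging lateral sums to obtain real ones is due to \'Ecalle \cite{Eca,EM}, and the condition $\re\nabla f=0$ is modelled on his organic average. Proposition \ref{prop:qa} combines versions of Ilyashenko's Phragm\'en--Lindel\"of theorem for cochains \cite{Ily91} and of the relative Watson lemma \cite{MaR}, written with $\bar\partial$-estimates in the manner of Dyn'kin \cite{Dyn}; we prove it in full. Testing quasianalyticity on polynomial arcs comes from Rolin, Sanz and Sch\"afke \cite{RSS07}.

\medskip

Section \ref{sec:germs} contains the Embedding Theorem and the properties of balanced germs. The class $\cA$ is constructed in Section \ref{sec:class}. We state and prove the Main Theorem in Section \ref{sec:main} and draw some consequences in Section \ref{sec:app}.

\section{Transasymptotic expansions of complex germs}\label{sec:germs}

\begin{notation*}
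The variable $t$ is real, positive and small. We use the logarithmic chart $t=e^{-\zeta}$ and write $\zeta=\xi+i\theta$. Germs $f(t,u)$ are taken at $t=0^+$, $u=0\in\C^n$, and $f(0)$ denotes the limit at this point. They are holomorphic in $u$, and we identify them with their restrictions to real $u$. A germ is \emph{real} (\emph{imaginary}) if it takes real (purely imaginary) values for real $u$. It is \emph{flat} if it is $O(t^N)$ for every $N$.

A subset of $[0,\infty)$ is \emph{natural} if its bounded subsets are finite. The additive monoid generated by a natural set is natural. We write $\Delta_r^n$ for the open polydisc of radius $r$ in $\C^n$.
\end{notation*}

\subsection{Lateral germs}

For $R,\delta>0$ and $\kappa>\pi$, put
\[
\Omega_R=\{\zeta:\ \xi>R|\zeta|^{1/2}\},\qquad
W_{\delta,\kappa}(\zeta)=
\begin{cases}
0&\text{if }|\theta|<\delta,\\
\exp\big(-e^{\xi\max(\delta,\kappa/\theta)}\big)&\text{otherwise.}
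\end{cases}
\]
Every horizontal strip lies in $\Omega_R$ for large $\xi$. The weight $W_{\delta,\kappa}$ increases when $\delta$ or $\kappa$ decreases. It is not symmetric in $\theta$.

\begin{defn}[Lateral germs]\label{def:lateral}
Let $\cL_n$ be the set of germs $f(t,u)=F(-\log t,u)$ where, for some $R,r>0$, the function $F:\Omega_R\times\Delta^n_r\to\C$ is $C^\infty$, is holomorphic in $u$, and satisfies the following conditions.
\begin{itemize}
\item[(L1)] $|\bar\partial F|\le CW_{\delta,\kappa}$ for some $C,\delta>0$ and $\kappa>\pi$, where $\bar\partial=\partial/\partial\bar\zeta$.
\item[(L2)] There are bounded holomorphic functions $c_\alpha$ on $\Delta_r^n$, zero for $\alpha$ outside a natural set, such that for every $N\ge0$ there is $R_N\ge R$ with
\[
F(\zeta,u)-\sum_{\alpha<N}c_\alpha(u)e^{-\alpha\zeta}=O(e^{-N\xi})\quad\text{on }\Omega_{R_N}\times\Delta_r^n.
\]
\end{itemize}
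\end{defn}

The $c_\alpha$ are determined by $f$. After increasing $R$, we may assume that $F$ is bounded. Since $F$ is holomorphic for $|\theta|<\delta$, the function $f$ is analytic in $t$ on an interval $(0,t_0)$ independent of $u$.

\begin{lem}\label{lem:L}
$\cL_n$ is a $\C$-algebra containing the powers $t^\alpha$, $\alpha\ge0$, and the holomorphic germs in $u$. Let $f\in\cL_n$ and write $u=(u',u_n)$.
\begin{enumerate}
\item The germs $\partial f/\partial u_j$ and $(f-f|_{u_j=0})/u_j$ are in $\cL_n$.
\item If $g\in(\cL_{l})^n$ and $g(0)=0$, then $f(t,g)\in\cL_l$.
\item If $f(0)=0\ne\frac{\partial f}{\partial u_n}(0)$, then there is $g\in\cL_{n-1}$ with $g(0)=0$ such that $g(t,u')$ is the only zero of $f(t,u',\cdot)$ in a fixed disc centred at $0$.
\item If $\alpha>0$ and $t^{-\alpha}f$ is bounded for real $u$, then $t^{-\alpha}f\in\cL_n$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion is clear, and (1) follows from Cauchy's estimates in $u$.

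(2) Let $G$ represent $g$, with constant coefficient $g_0$ in (L2). After shrinking its domain, $G$ takes values in $\Delta^n_{r/2}$. Then
\[
\bar\partial\big(F(\zeta,G)\big)=(\bar\partial F)(\zeta,G)+\sum_j\frac{\partial F}{\partial u_j}(\zeta,G)\,\bar\partial G_j
\]
gives (L1). For (L2), apply Taylor's formula to each $c_\alpha$ at $g_0$, using $G-g_0=O(e^{-\varepsilon\xi})$ for some $\varepsilon>0$.

(3) We may assume $\frac{\partial f}{\partial u_n}(0)=1$. Choose $r'$ small, and then $R$ large and $u'$ small, so that $|\partial F/\partial u_n-1|\le1/4$ for $|u_n|\le r'$ and $|F(\zeta,u',0)|\le r'/4$. Then $u_n\mapsto u_n-F$ is a contraction of this disc. Its fixed point $G(\zeta,u')$ is smooth and is holomorphic in $u'$. The identity $\bar\partial G=-\bar\partial F/(\partial F/\partial u_n)$ gives (L1). The same contraction argument applies to $c_0(u)+\sum_{0<\alpha<N}c_\alpha(u)s_\alpha$, where the finitely many $s_\alpha$ are small independent variables. Its zero is bounded and holomorphic in $(u',s)$, and for $s_\alpha=e^{-\alpha\zeta}$ it differs from $G$ by $O(e^{-N\xi})$. Expanding in $s$ gives (L2).

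(4) The hypothesis forces $c_\beta=0$ for $\beta<\alpha$, so $e^{\alpha\zeta}F$ satisfies (L2). For (L1), note that $e^{\alpha\xi}W_{\delta,\kappa}=O(W_{\varepsilon\delta,\varepsilon\kappa})$ whenever $\pi/\kappa<\varepsilon<1$.
\end{proof}

\subsection{Quasianalyticity}

If $g$ is smooth, bounded and integrable on an open set $U\subseteq\C$, its Cauchy transform $\mathcal Cg(\zeta)=\frac1\pi\int_U g(\zeta')(\zeta-\zeta')^{-1}\,d\xi'd\theta'$ is continuous on $\C$ and satisfies
\begin{equation}\label{eq:cauchy}
\bar\partial\,\mathcal Cg=g\ \text{ on }U,\qquad|\mathcal Cg|\le2\|g\|_\infty+\|g\|_1 .
\end{equation}

\begin{prop}[Quasianalyticity]\label{prop:qa}
A flat germ in $\cL_0$ is zero. Hence every nonzero $f\in\cL_0$ satisfies $f\sim ct^\alpha$ for some $c\in\C^\times$ and $\alpha\ge0$.
\end{prop}

\begin{proof}
Let $F$ represent a flat germ, so that all $c_\alpha$ vanish. We may assume that $F$ is smooth near the closure of $\Omega=\Omega_R$ and that $|F|\le1$ there.

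\emph{Step 1: there is $k_0>0$ such that, on every horizontal strip, $|F|\le\exp(-e^{k_0\xi})$ for large $\xi$.}

Let $\psi=\zeta-2R\zeta^{1/2}$. Then $\re\psi\le\xi$ on $\Omega$ and $\re\psi\le0$ on $\partial\Omega$. For an integer $n\ge2$, put $g_n=e^{n\psi}\bar\partial F$. By (L1),
\[
|g_n|\le C\exp(n\xi-e^{\delta\xi})\le C\Big(\frac{n+1}{\delta}\Big)^{(n+1)/\delta}e^{-\xi}.
\]
As $e^{-\xi}$ is integrable on $\Omega$, \eqref{eq:cauchy} gives $|\mathcal Cg_n|\le n^{bn}$, with $b>0$ independent of $n$.

The function $e^{n\psi}F-\mathcal Cg_n$ is holomorphic on $\Omega$, and its modulus on $\partial\Omega$ is at most $1+n^{bn}$. It is bounded on $\Omega_{R_n}$ by (L2), and it is $O(\exp(nR_n|\zeta|^{1/2}))$ on the rest of $\Omega$. Multiply it by $\exp(-\varepsilon\zeta^{3/4})$, apply the maximum principle and let $\varepsilon\to0$. We obtain
\[
|F|\le3n^{bn}e^{-n\re\psi}\quad\text{on }\Omega .
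\]
On a horizontal strip, $\re\psi\ge\xi/2$ for large $\xi$. Taking $k_0=1/(4b)$ and $n=\lfloor e^{k_0\xi}\rfloor$ gives $|F|\le3e^{-n\xi/4}$, which proves Step 1.

\smallskip
Fix $\pi<\kappa_1<\kappa_2<\kappa$, and put $\tau=\kappa/\kappa_2>1$ and $\eta=\frac12(\tau-1)(1-\pi/\kappa_1)>0$. Let $P(k)$ be the following statement: for every compact $J\subseteq(0,\kappa_2/k)$, we have $|F|\le\exp(-e^{k\xi})$ for $\theta\in J$ and large $\xi$. Step 1 gives $P(k_0)$.

\emph{Step 2: $P(k)$ implies $P((1+\eta)k)$.}

Every compact subset of $(0,\kappa_2/k)$ lies in the interior of an interval
\[
J=[\theta_0,\theta_0+\pi/\omega]\subseteq(0,\kappa_2/k)\quad\text{with}\quad\omega\le\pi k/\kappa_1 .
\]
For large $L$, consider the rectangle $Q=[L,\tau L]\times J$. Since $\kappa/\theta\ge\tau k$ on $J$, we have $|\bar\partial F|\le C\exp(-e^{\tau kL})$ on $Q$. By \eqref{eq:cauchy}, the Cauchy transform $F_1$ of $\bar\partial F|_Q$ is bounded by $\varepsilon_L=\exp(-\frac12e^{\tau kL})$.

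The function $G=(F-F_1)/2$ is holomorphic inside $Q$ and bounded by $1$. By $P(k)$, it is bounded by $\varepsilon_L$ on the right side of $Q$. Comparing $\log|G|$ with a harmonic function, we get
\begin{equation}\label{eq:two}
\log|G|\le(\log\varepsilon_L)\,\frac{\sinh(\omega(\xi-L))}{\sinh(\omega(\tau L-L))}\,\sin(\omega(\theta-\theta_0))\quad\text{on }Q.
\end{equation}
Take $\xi=L+1$ and $\theta$ in a compact subset of the interior of $J$. As $\tau k-\omega(\tau-1)\ge(1+2\eta)k$, we find $\log|G|\le-ce^{(1+2\eta)kL}$, with $c>0$ independent of $L$. Since $|F|\le2|G|+\varepsilon_L$ and $\tau>1+2\eta$, Step 2 follows.

\smallskip
\emph{Step 3.} Choose $k$ such that $P(k)$ holds and $\kappa_2/k<\delta$, and take $J$ as above. Now $F$ itself is holomorphic for $\theta\in J$. Apply the comparison \eqref{eq:two} to $F$ on $[L,L']\times J$, with $L$ fixed. At a fixed interior point it gives $\log|F|\le-ce^{(k-\omega)L'}$ for all large $L'$. As $\omega<k$, the function $F$ vanishes on this half-strip. By analytic continuation in $|\theta|<\delta$, it vanishes for large real $\zeta$.
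\end{proof}

\subsection{Embedding}

Let $\cP$ be the additive group of finite sums $\sum_{\alpha>0}b_\alpha t^{-\alpha}$ with real coefficients, ordered as germs at $0^+$. A \emph{flat monomial} is a germ $t^\beta e^{-p}$ with $\beta\in\R$ and $0<p\in\cP$.

\begin{defn}
Let $\cE_n$ be the $\C$-algebra of germs
\begin{equation}\label{eq:rep}
f(t,u)=a(t,u,\mm_1,\dots,\mm_s),
\end{equation}
where $s\ge0$, $a(t,u,z)\in\cL_{n+s}$ and the $\mm_j=t^{\beta_j}e^{-p_j}$ are flat monomials.
\end{defn}

Write $a=\sum_{\nu\in\mathbb N^s}a_\nu(t,u)z^\nu$. The $a_\nu$ belong to $\cL_n$. On a common domain $(0,t_0)\times\Delta^n_r$ they are analytic in $t$ and satisfy $|a_\nu|\le Cr^{-|\nu|}$. For $q\in\cP$, put
\[
f_q=\sum_{\nu\cdot p=q}a_\nu\,t^{\nu\cdot\beta}\in\cL_n[t^{-1}].
\]
By Dickson's lemma, these sums are finite and the set $\{\nu\cdot p:\nu\in\mathbb N^s\}$ is well ordered. After decreasing $t_0$, absolute convergence gives
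\begin{equation}\label{eq:sum}
f=\sum_\nu a_\nu\mm^\nu=\sum_qf_qe^{-q}\quad\text{on }(0,t_0)\times\Delta^n_r .
\end{equation}

The next statement is the analogue for $\cL$ of the Embedding Theorem of \cite{RSS24}. Its proof is simpler, because the monomials occupy analytic variables.

\begin{thm}[Embedding]\label{thm:embedding}
The germs $f_q$ depend only on $f\in\cE_n$, and they determine $f$. If $f\in\cE_0$ is nonzero and $q$ is least with $f_q\ne0$, then $f\sim f_qe^{-q}$.
\end{thm}

\begin{proof}
Let first $n=0$ and fix a representation \eqref{eq:rep}. If the germ of $f_q$ is zero, then $f_q$ vanishes on $(0,t_0)$ by analyticity. So if all the germs $f_q$ are zero, then $f=0$ by \eqref{eq:sum}. Otherwise, let $q$ be least with $f_q\ne0$. Then \eqref{eq:sum} splits as
\[
f=f_qe^{-q}+\sum_{\nu\cdot p>q}a_\nu\mm^\nu .
\]
The index set of the last sum has finitely many minimal elements $\nu^1,\dots,\nu^l$ for the product order, so this sum is $O(\mm^{\nu^1}+\dots+\mm^{\nu^l})$. Each $e^q\mm^{\nu^j}$ is flat, whereas $f_q\sim ct^\alpha$ with $c\ne0$ by Proposition \ref{prop:qa}. Thus $f\sim f_qe^{-q}$, and in particular $f\ne0$.

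For general $n$, apply this to each small fixed $u$: a representation of the zero germ has all $f_q$ identically zero. Applied to the difference of two representations of $f$, this proves uniqueness. Conversely, if all the germs $f_q$ are zero, then $f=0$ by analyticity and \eqref{eq:sum}.
\end{proof}

\begin{prop}[Derivation]\label{prop:der}
For $f$ as in \eqref{eq:rep}, the germ
\begin{equation}\label{eq:nabla}
\nabla f=\sum_{j=1}^sp_j\mm_j\frac{\partial a}{\partial z_j}(t,u,\mm)
\end{equation}
depends only on $f$. The map $\nabla$ is a derivation of $\cE_n$ which vanishes on $\cL_n$. If $f\in\cE_0$ is flat and nonzero, then $\nabla f\sim qf$ for some $0<q\in\cP$.
\end{prop}

\begin{proof}
By absolute convergence, the right-hand side of \eqref{eq:nabla} equals
\[
\sum_\nu(\nu\cdot p)a_\nu\mm^\nu=\sum_qq\,f_qe^{-q},
\]
which depends only on $f$ by Theorem \ref{thm:embedding}. It lies in $\cE_n$, because $p_j\mm_j$ is a linear combination of flat monomials. The Leibniz rule and the vanishing on $\cL_n$ are clear from \eqref{eq:nabla}.

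Let $f\in\cE_0$ be flat and nonzero, and let $q$ be least with $f_q\ne0$. Since $f\sim f_qe^{-q}$ and $f_q$ is not flat, $q>0$. The terms of $\nabla f$ with $\nu\cdot p>q$ sum to $O(\max_jp_j\cdot\sum_j\mm^{\nu^j})$, in the notation of the previous proof. Hence $\nabla f\sim qf_qe^{-q}\sim qf$.
\end{proof}

\subsection{Balanced germs}

\begin{defn}
A germ $f\in\cE_n$ is \emph{balanced} if $f$ is real and $\nabla f$ is imaginary. We denote by $\cB_n$ the set of balanced germs.
\end{defn}

\begin{prop}\label{prop:B}
$\cB_n$ is an $\R$-algebra containing all real germs in $\cL_n$. Statements (1)--(4) of Lemma \ref{lem:L} hold with $\cB$ in place of $\cL$. Every flat germ in $\cB_0$ is zero.
\end{prop}

\begin{proof}
The first assertion follows from Proposition \ref{prop:der}. Write $f=a(t,u,\mm)$. Finitely many germs can always be written with the same tuple $\mm$.

(1) Both operations can be performed on $a$. They commute with $\nabla$, and they preserve real germs and imaginary germs.

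(2) If $g=b(t,v,\mm)$, then $a(t,b(t,v,z),z)$ is lateral. So $f(t,g)\in\cE_l$, and \eqref{eq:nabla} gives
\begin{equation}\label{eq:chain}
\nabla\big(f(t,g)\big)=(\nabla f)(t,g)+\sum_j\frac{\partial f}{\partial u_j}(t,g)\,\nabla g_j .
\end{equation}
If $f$ and the $g_j$ are balanced, the right-hand side is imaginary.

(3) Let $b(t,u',z)$ be the lateral solution of $a(t,u',b,z)=0$ and put $g=b(t,u',\mm)$. This is the only zero of $f(t,u',\cdot)$ in a fixed disc centred at $0$. For real $u'$, the zeros are symmetric under conjugation, so $g$ is real. By \eqref{eq:chain}, $\nabla g$ is the value of $-\nabla f/(\partial f/\partial u_n)$ at $(t,u',g)$, which is imaginary.

(4) As $f-a(t,u,0)$ is flat, $t^{-\alpha}a(t,u,t^\alpha z)$ is bounded for real $(u,z)$, and hence is lateral. Substituting the flat monomials $t^{-\alpha}\mm_j$ for $z_j$ gives $t^{-\alpha}f\in\cE_n$. Finally, $\nabla(t^{-\alpha}f)=t^{-\alpha}\nabla f$.

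If $f\in\cB_0$ were flat and nonzero, then by Proposition \ref{prop:der} the imaginary germ $\nabla f/(qf)$ would tend to $1$, which is absurd.
\end{proof}

\section{A generalized quasianalytic class}\label{sec:class}

We now use real variables $x=(x_1,\dots,x_m)$, called \emph{generalized}, and $y=(y_1,\dots,y_n)$, called \emph{standard}. They range over boxes
\[
I_{m,n,\mathbf r}=\prod_{i\le m}[0,r_i)\times\prod_{j\le n}(-r_{m+j},r_{m+j}).
\]
The germ of a function at a point $c$ of a box is regarded, by translation, as a germ at the origin. Its generalized variables are the $x_i$ with $c_i=0$, and its other variables are standard.

We use the following result of Rolin and Servi \cite[1.8, 1.15, 1.20 and Theorem A]{RS}.

\begin{fact}\label{fact:RS}
Let $\cA_{m,n,\mathbf r}$ be $\R$-algebras of continuous functions on the boxes $I_{m,n,\mathbf r}$, of class $C^1$ in the interior, and let $\cA_{m,n}$ be the algebras of their germs at the origin. Assume the following.
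\begin{enumerate}
\item The coordinate functions are in the class. The class is closed under restriction to smaller boxes, under adding, permuting and rescaling variables, under setting a variable equal to zero, and under regarding standard variables as generalized ones. Each function extends within the class to a larger box.
\item The germ of each function at each point of its box lies in the corresponding algebra $\cA_{m',n'}$.
\item There are injective algebra morphisms $f\mapsto\widehat f$, compatible with adding variables, from $\cA_{m,n}$ to the algebra $\R[[X^*,Y]]$ of generalized power series.
\item The algebras of germs contain the monomials $x_i^\alpha$, $\alpha\ge0$. They are closed under ramifications, permutations, setting a variable equal to zero, blow-up charts, and composition and implicit functions in the standard variables, all compatibly with $f\mapsto\widehat f$. If $\widehat f$ is divisible by a monomial, then $f$ is divisible by it within the class.
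\end{enumerate}
Then the expansion $\R_\cA$ of the real field by these functions is o-minimal and polynomially bounded.
\end{fact}

Such a collection $\cA$ is a \emph{generalized quasianalytic class}.

\subsection{Splitting}

\begin{defn}
Let $\cS_{m,n}$ be the algebra of germs at the origin of the form
\[
f(x,y)=F(x^{a_1},\dots,x^{a_s},y),
\]
where $F$ is a real $C^\infty$ germ at $0\in\R^{s+n}$ and $a_1,\dots,a_s\in[0,\infty)^m\setminus\{0\}$. Put $\widehat f=\widehat F(X^{a_1},\dots,X^{a_s},Y)$, where $\widehat F$ is the Taylor series of $F$.
\end{defn}

For each $N$, the series $\widehat f$ has finitely many terms of total degree less than $N$, and their sum approximates $f$ up to $O(\|(x,y)\|^N)$. Hence $\widehat f$ depends only on $f$. The germs of $f$ at nearby points are again in $\cS$.

\begin{defn}[Stable families]
A family $\cF$ of subalgebras $\cF_{m,n}\subseteq\cS_{m,n}$ is \emph{stable} if it contains the analytic germs and the monomials $x^a$, and has the following properties.
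\begin{itemize}
\item[(S1)] It is closed under $x_i\partial/\partial x_i$ and $\partial/\partial y_j$.
\item[(S2)] If $g\in\cS_{m,n}$, and $x_i^\alpha g$ or $y_jg$ is in $\cF$, then $g\in\cF$.
\item[(S3)] If $f\in\cF_{m,n}$, then $f\circ\sigma\in\cF_{m',n'}$ for every map
\[
\sigma(x',y')=\big((x')^{b_1}U_1,\dots,(x')^{b_m}U_m,g_1,\dots,g_n\big)
\]
with $b_i\in[0,\infty)^{m'}\setminus\{0\}$, $U_i,g_j\in\cF_{m',n'}$, $U_i(0)>0$ and $g_j(0)=0$.
\item[(S4)] If $f(x,y,w)\in\cF_{m,n+1}$ and $f(0)=0\ne\frac{\partial f}{\partial w}(0)$, then the solution $g$ of $f(x,y,g)=0$, $g(0)=0$, is in $\cF_{m,n}$.
\end{itemize}
\end{defn}

The family $\cS$ is stable, by the chain rule and the $C^\infty$ implicit function theorem, and these operations commute with $f\mapsto\widehat f$. Ramifications, permutations, blow-up charts and compositions in the standard variables are all instances of (S3).

\begin{lem}[Splitting]\label{lem:split}
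Let $f\in\cS_{m,n}$ and $i\le m$. There are unique germs $f_{i,\beta}\in\cS_{m-1,n}$, not involving $x_i$ and zero for $\beta$ outside a natural set, such that for every $\alpha>0$,
\[
f=\sum_{\beta<\alpha}x_i^\beta f_{i,\beta}+x_i^\alpha r_\alpha\quad\text{with }r_\alpha\in\cS_{m,n}.
\]
These identities hold on a neighbourhood independent of $\alpha$, and $\widehat f=\sum_\beta X_i^\beta\widehat{f_{i,\beta}}$.
\end{lem}

\begin{proof}
Apply Taylor's formula with integral remainder, to a high enough order, to $F$ in those arguments $x^{a_j}$ which involve $x_i$. Then collect the terms according to the exponent of $x_i$. Uniqueness follows by letting $x_i\to0$.
\end{proof}

\subsection{Restriction to arcs}

\begin{defn}
An \emph{arc} is a tuple $\gamma$ of $m+n$ formal series $\sum_{\alpha>0}c_\alpha t^\alpha$, with real coefficients and natural support, of which the first $m$ are nonzero with positive leading coefficient. Let $\gamma^{\le N}$ be the sum of the terms of exponent at most $N$, and put
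\[
\gamma_N(t,u)=\gamma^{\le N}(t)+t^Nu,\qquad u\in\R^{m+n}.
\]
A germ $f\in\cS_{m,n}$ is \emph{arcwise balanced} if, for every arc $\gamma$, we have $f\circ\gamma_N\in\cB_{m+n}$ for all sufficiently large $N$.
\end{defn}

For $f\in\cS_{m,n}$, an arc $\gamma$ and $K>0$, we have for all large $N$
\begin{equation}\label{eq:approx}
f\circ\gamma_N=\big(\widehat f(\gamma)\big)^{\le K}+o(t^K),\quad\text{uniformly for }\|u\|\le1 .
\end{equation}
Indeed, this holds for the coordinates and for the monomials $x^a$, and follows for $f$ by Taylor's formula.

\begin{lem}\label{lem:arc}
The arcwise balanced germs form a stable family.
\end{lem}

\begin{proof}
We use Proposition \ref{prop:B} throughout. It shows that these germs form algebras containing the analytic germs. If a component of $\gamma$ has leading term $ct^\beta$ and $N>\beta$, then the corresponding component of $\gamma_N$ is
\begin{equation}\label{eq:unit}
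ct^\beta(1+\epsilon),\quad\text{with $\epsilon$ balanced and }\epsilon(0)=0 .
\end{equation}
All real powers of $1+\epsilon$ are balanced, so the monomials are arcwise balanced.

(S1) Composing a partial derivative of $f$ with $\gamma_N$ gives $t^{-N}$ times the corresponding $u$-derivative of $f\circ\gamma_N$. Since $x_i\partial f/\partial x_i$ and $\partial f/\partial y_j$ are bounded, we may divide by $t^N$ within $\cB$.

(S2) If the relevant component of $\gamma$ is nonzero, use \eqref{eq:unit} and divide by a power of $t$, which is allowed as $g$ is bounded. Otherwise the variable is some $y_j$, and $(y_jg)\circ\gamma_N=t^Nu_{m+j}\cdot(g\circ\gamma_N)$. Divide by $u_{m+j}$ and then by $t^N$.

(S3) The components of $\sigma$ are arcwise balanced. If $\gamma$ is an arc, so is $\gamma'=\widehat\sigma(\gamma)$. Fix $K$ such that $f\circ\gamma'_K$ is balanced. For large $N$, the tuple
\[
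v=t^{-K}\big(\sigma\circ\gamma_N-(\gamma')^{\le K}\big)
\]
tends to $0$ by \eqref{eq:approx}, and hence is balanced. So $f\circ\sigma\circ\gamma_N=(f\circ\gamma'_K)(t,v)$ is balanced.

(S4) We know that $g\in\cS_{m,n}$. Given $\gamma$, let $\lambda=\widehat g(\gamma)$, and fix $K$ such that $f\circ(\gamma,\lambda)_K$ is balanced. By composition, for $N>K$ the germ
\[
\varphi(t,u,v)=f\big(\gamma_N(t,u),\lambda^{\le K}+t^Kv\big)
\]
is balanced. For large $N$, the germ $v_0=t^{-K}(g\circ\gamma_N-\lambda^{\le K})$ tends to $0$ by \eqref{eq:approx}. The mean value theorem gives
\[
t^{-K}\varphi=(v-v_0)\Big(\frac{\partial f}{\partial w}(0)+o(1)\Big).
\]
Thus $t^{-K}\varphi$ is balanced and vanishes at the origin, where its $v$-derivative is $\frac{\partial f}{\partial w}(0)\ne0$. Its implicit function is $v_0$. Hence $v_0$ is balanced, and so is $g\circ\gamma_N$.
\end{proof}

Arcs do not lie in the faces $x_i=0$, so we impose a condition there as well.

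\begin{defn}
By recursion on $m$, a germ $f\in\cS_{m,n}$ is \emph{good} if it is arcwise balanced and all the germs $f_{i,\beta}$ are good.
\end{defn}

\begin{lem}\label{lem:good}
The good germs form a stable family.
\end{lem}

\begin{proof}
By Lemma \ref{lem:arc}, we only need to check the coefficients of the germ produced by each operation. For analytic germs, monomials, sums, products, dummy variables, (S1) and (S2), this follows by induction on $m$ from uniqueness in Lemma \ref{lem:split}. Indeed,
\[
(fg)_{i,\beta}=\sum_{\beta'\le\beta}f_{i,\beta'}g_{i,\beta-\beta'},\qquad
\Big(x_i\frac{\partial f}{\partial x_i}\Big)_{i,\beta}=\beta f_{i,\beta},\qquad
(x_i^\alpha g)_{i,\alpha+\beta}=g_{i,\beta},
\]
and the operations in the other variables commute with $f\mapsto f_{i,\beta}$.

(S3) We use induction on $m'$; for $m'=0$ there are no coefficients to check. Fix $\alpha>0$ and a generalized variable, say $x_1'$. It suffices to find a good germ which differs from $f\circ\sigma$ by $O((x_1')^\alpha)$.

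Let $J$ be the set of those $i$ for which $(x')^{b_i}$ involves $x_1'$. Split $f$ successively in the variables $x_i$, $i\in J$. Up to the allowed error, we may replace $f$ by a finite sum of terms $x_J^\beta f_\beta$, where $f_\beta$ is good and does not involve $x_J$.

Let $U_i^0,g_j^0$ be the restrictions of $U_i,g_j$ to $x_1'=0$; they are good. Let $\sigma^0$ be obtained from $\sigma$ by deleting the components in $J$ and setting $x_1'=0$. It is a map as in (S3), with $m'-1$ generalized variables. The germs $v_i=U_i/U_i^0-1$ and $w_j=g_j-g_j^0$ are $O((x_1')^\varepsilon)$ for some $\varepsilon>0$. Apply Taylor's formula at $(v,w)=0$ to
\[
(v,w)\longmapsto(1+v_J)^\beta f_\beta\big((x_i(1+v_i))_{i\notin J},\,y+w\big),
\]
whose derivatives of each order are bounded uniformly in $(x,y)$. Up to the allowed error, $f\circ\sigma$ is then a polynomial in:
\begin{itemize}
\item monomials in $x'$ and the germs $U_i,g_j,g_j^0$;
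\item real powers of the $U_i^0$;
\item germs $(Df_\beta)\circ\sigma^0$, where $D$ is a product of operators from (S1).
\end{itemize}
All these are good, the last two kinds by the inductive hypothesis.

(S4) We use induction on $m$ and consider the variable $x_1$. The germ $g_{1,0}$ is the implicit function of $f_{1,0}$, so it is good. Let $\alpha>0$ and suppose that $g_{1,\beta}$ is good for all $\beta<\alpha$. Then $P=\sum_{\beta<\alpha}x_1^\beta g_{1,\beta}$ is good, and so is $f(x,y,P)$ by (S3). Applying the mean value theorem between $P$ and $g$ and letting $x_1\to0$, we get
\[
\big(f(x,y,P)\big)_{1,\alpha}=-g_{1,\alpha}\cdot\frac{\partial f_{1,0}}{\partial w}(x_2,\dots,x_m,y,g_{1,0}).
\]
The last factor is good and nonzero at the origin, so its inverse is good by (S3). Hence $g_{1,\alpha}$ is good. We conclude by induction along the natural set of exponents of $x_1$ in $g$.
\end{proof}

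\subsection{The class $\cA$}

\begin{defn}
Let $\cA_{m,n,\mathbf r}$ consist of the restrictions to $I_{m,n,\mathbf r}$ of the functions which are defined on a box with strictly larger radii and have a good germ at every point.
\end{defn}

\begin{thm}\label{thm:class}
$\cA$ is a generalized quasianalytic class. Hence $\R_\cA$ is o-minimal and polynomially bounded. It defines all restricted analytic functions and all real powers.
\end{thm}

\begin{proof}
Conditions (1) and (2) of Fact \ref{fact:RS} follow from the definition and Lemma \ref{lem:good}.

The family of germs $\cA_{m,n}$ is stable. Indeed, at points near the origin each of (S1)--(S4) reduces to operations of the same kinds, to which Lemma \ref{lem:good} applies. For (S3), a component $(x')^{b_i}U_i$ which vanishes at the point is again a monomial times a good positive unit, and one which does not vanish is substituted into a standard variable. For (S2), at points where the divisor is nonzero we multiply by an analytic germ. Moreover, if $f\in\cA_{m,n}$ then $f_{i,\beta}\in\cA_{m-1,n}$, because by Lemma \ref{lem:split} the germs of $f_{i,\beta}$ at nearby points are coefficients of germs of $f$.

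To prove (3), let $f\in\cA_{m,n,\mathbf r}$ with $\widehat f=0$, and let $c$ be an interior point of the box. The function $\varphi(t)=f(tc)$ is $C^\infty$ on $(0,1]$. Its germ at $0^+$ is flat. It is also balanced, as we see by taking the arc $\gamma=tc$ and setting $u=0$. By Proposition \ref{prop:B}, this germ is zero. If $\varphi$ vanishes on $(0,t_1]$ with $t_1<1$, then $\varphi(t_1+t)$ is flat, and it is balanced since $f$ is good at $t_1c$. So $\varphi$ vanishes beyond $t_1$. It follows that $f(c)=0$, and $f=0$ by continuity.

In (4), only monomial division remains. If $X_i^\alpha$ divides $\widehat f$, then $f_{i,\beta}=0$ for $\beta<\alpha$ by (3), so $f/x_i^\alpha\in\cS_{m,n}$ by Lemma \ref{lem:split}. If $Y_j$ divides $\widehat f$, then $f|_{y_j=0}=0$ by (3), so $f/y_j\in\cS_{m,n}$ by Taylor's formula. In both cases the quotient is in $\cA$ by (S2).

The last assertion holds because $\cA$ contains all analytic germs and all monomials.
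\end{proof}

\begin{rem}\label{rem:one}
Let $h\in\cS_{1,0}$ be analytic for $x>0$. Its coefficients $h_{1,\beta}$ are constants, so $h\in\cA_{1,0}$ as soon as $h$ is arcwise balanced. To check this we shall use the logarithmic chart. If $\gamma$ has leading term $ct^\alpha$ and $N>\alpha$, then $\gamma_N=ct^\alpha(1+\epsilon)=e^{-Z}$, where
\[
Z(\zeta,u)=\alpha\zeta-\log c-\log(1+\epsilon)
\]
and $\epsilon$ is a finite sum of positive powers of $e^{-\zeta}$ with coefficients affine in $u$. The function $Z$ is holomorphic for large $\xi$ and $|u|<1$, and $Z-\alpha\zeta\to-\log c$ uniformly as $\xi\to\infty$. Given $R$, it maps $\Omega_{R'}\times\Delta^1_1$ into $\Omega_R$ for large $R'$. Each $e^{-\beta Z}$, $\beta\ge0$, satisfies (L2).
\end{rem}

\section{The Main Theorem}\label{sec:main}

\subsection{Transition maps}

An isolated singularity of a real analytic planar vector field is \emph{elementary} if its linear part has a nonzero eigenvalue. If it has a hyperbolic sector, it is either a \emph{saddle}, with eigenvalues of ratio $-\lambda<0$, or \emph{semi-hyperbolic}, with exactly one zero eigenvalue. A saddle is \emph{resonant} if $\lambda\in\mathbb Q$.

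Choose analytic transversals to the two separatrices bounding the sector. Parametrize them analytically, so that $0$ lies on the separatrix and positive values lie on the side of the sector. Following the trajectories from one transversal to the other defines a germ at $0^+$, the \emph{transition map}. We call a germ \emph{definable} if it has a definable representative.

\begin{mainthm}
The structure $\R_{\cA,\exp}=(\R_\cA,\exp)$ is o-minimal. It defines every transition map at every elementary singularity of every real analytic planar vector field.
\end{mainthm}

By \cite[Theorem B]{DS}, a polynomially bounded o-minimal expansion of the real field which defines $\exp|_{[0,1]}$ remains o-minimal when $\exp$ is added. So the first assertion follows from Theorem \ref{thm:class}. The second is proved in Subsection \ref{sub:proof}. From now on, ``definable'' refers to $\R_{\cA,\exp}$.

\subsection{Invariant germs}

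For a holomorphic function $g$, write $g^*(x)=\overline{g(\bar x)}$. A \emph{reversible germ} is a holomorphic germ $\phi\ne\mathrm{id}$ at $0\in\C$, tangent to the identity, such that $\phi^*=\phi^{-1}$. It has the form
\[
\phi(x)=x+icx^{k+1}+\cdots,\qquad k\ge1,\ c\in\R^\times .
\]
Put $z=2\pi/(k|c|x^k)$ and
\[
H_R=\{x:\ |\arg x|<\pi/(2k),\ \re z>R,\ |\im z|<3\pi\}.
\]
For large $R$, this set lies in any given sector around the positive real axis.

\begin{defn}
A real germ $E$ at $0^+$ is \emph{$\phi$-invariant} if, for some $R$, it extends to a bounded holomorphic function on $H_R$ with $E\circ\phi=E$ on $H_R\cap\phi^{-1}(H_R)$.
\end{defn}

This notion is the same for $\phi$ and $\phi^{-1}$, so we assume $c<0$. Then $z\circ\phi=z+2\pi i+o(1)$. We recall the classical theorem on Fatou coordinates (see \cite{Vor} and \cite[\S21]{IY}). On the Riemann surface of the logarithm, consider the sectors
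\[
S_j=\Big\{x:\ \big(j-\tfrac12\big)\frac\pi k<-\arg x<\big(j+\tfrac32\big)\frac\pi k\Big\},\qquad j\in\mathbb Z,
\]
which are bisected by the attracting and repelling directions of $\phi$.

\begin{fact}\label{fact:fatou}
The equation $\Phi\circ\phi=\Phi+2\pi i$ has a unique formal solution
\[
\widehat\Phi=\Lambda+\sum_{n\ge1}b_nx^n,\qquad\Lambda=\sum_{n=1}^kb_{-n}x^{-n}+\mu\log x,
\]
and $b_{-k}x^{-k}=z$. For each $j$ it has a holomorphic solution $\Phi_j$, defined near $0$ on every closed subsector of $S_j$, such that $\Phi_j-\Lambda$ has asymptotic expansion $\sum_{n\ge1}b_nx^n$ there. As a function of $x\in\C^\times$, $\Phi_j-\Lambda$ depends only on $j$ modulo $2k$. On each closed subsector of $S_j\cap S_{j+1}$, we have $\Phi_{j+1}-\Phi_j=O(\exp(-c'|x|^{-k}))$ for some $c'>0$.
\end{fact}

Since $\phi^*=\phi^{-1}$, the conjugate of $\widehat\Phi$ solves the same equation. So $\widehat\Phi$ has real coefficients. Put
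\[
A_j=e^{\Lambda-\Phi_j},\qquad w=e^{-\Phi_0}=A_0e^{-\Lambda},\qquad E_\phi=\tfrac12(w+w^*).
\]
On a small sector around the positive axis, $w$ and $w^*$ are bounded and invariant under $\phi$. Hence $E_\phi$ is a $\phi$-invariant germ. On the positive axis, $E_\phi\sim w\sim e^{-\Lambda}$.

\begin{lem}\label{lem:inv}
There is a holomorphic germ $\chi(s)=s+O(s^2)$ with $E_\phi=\chi(w)$. Every $\phi$-invariant germ has the form $g(E_\phi)$, with $g$ real analytic at $0$.
\end{lem}

\begin{proof}
On $H_R$ we have $d\Phi_0/dz\to1$, and $\im\Phi_0\to0$ on the positive axis. Hence $\im\Phi_0-\im z\to0$ on $H_R$. For large $R$, the map $\Phi_0$ is therefore injective on $H_R$, and its image contains a half-strip $\{\re\Phi>R',\ |\im\Phi|<2\pi\}$.

If $E$ is $\phi$-invariant, then $E\circ\Phi_0^{-1}$ takes equal values at points of this half-strip which differ by $2\pi i$. So $E$ is a bounded holomorphic function of $w$ on a punctured disc, and this function extends to $0$. For $E=E_\phi$ we obtain $\chi$, which is tangent to the identity since $E_\phi\sim w$. In general we obtain $E=g(E_\phi)$ with $g$ holomorphic. As $g$ is real on an interval $(0,\varepsilon)$, it is real analytic.
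\end{proof}

\begin{lem}\label{lem:A}
Let $\gamma$ be an arc in one generalized variable, with leading exponent $\alpha$. Then $A_0\circ\gamma_N\in\cL_1$ for all $N>\alpha$.
\end{lem}

\begin{proof}
Choose a smooth partition of unity $(\eta_j)_{j\in\mathbb Z}$ on $\R$, with uniformly bounded first derivatives, such that $\eta_j$ is supported in $[j-\frac38,j+\frac{11}8]$ and $\eta_0=1$ on $[-\frac14,\frac54]$. With $Z$ as in Remark \ref{rem:one}, put
\[
F(\zeta,u)=\sum_j\eta_j(k\alpha\theta/\pi)\,A_j\big(e^{-Z(\zeta,u)}\big).
\]
Since $\im Z-\alpha\theta\to0$, this is defined for large $\xi$. It is smooth, is holomorphic in $u$, and represents $A_0\circ\gamma_N$. The $A_j$ have a common asymptotic expansion, and the estimates are uniform in $j$ by periodicity. This gives (L2).

At each point at most two consecutive $\eta_j$ are involved, and $\sum_j\eta_j'=0$. So $\bar\partial F$ is a bounded multiple of some $(A_j-A_{j+1})(e^{-Z})$, and
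\[
\bar\partial F=O\big(\exp(-c''e^{k\alpha\xi})\big)\quad\text{for some }c''>0 .
\]
Moreover, $\bar\partial F=0$ for $-\pi/4\le k\alpha\theta\le5\pi/4$. Take $\kappa=9\pi/8$ and $\delta=\min(k\alpha/2,\pi/(4k\alpha))$. Wherever $\bar\partial F\ne0$, we have $|\theta|\ge\delta$ and $\max(\delta,\kappa/\theta)\le\frac9{10}k\alpha$. This gives (L1).
\end{proof}

\begin{prop}[Balancing]\label{prop:balance}
There is a real analytic germ $\rho(s)=s+O(s^2)$ such that $h=e^\Lambda\rho(E_\phi)$ belongs to $\cA_{1,0}$. Consequently, every $\phi$-invariant germ is definable.
\end{prop}

\begin{proof}
Define a holomorphic germ $V(s)=s+O(s^2)$ by $V(\chi(w))=w\chi'(w)$. For real $s$, put
\[
\rho(s)=s\exp\int_0^s\Big(\frac1{\re V(s')}-\frac1{s'}\Big)ds'.
\]
The integrand is real analytic at $0$. Hence so is $\rho$, and
\begin{equation}\label{eq:rho}
\rho'\cdot\re V=\rho .
\end{equation}
The germ $\Theta(w)=\rho(\chi(w))/w$ is holomorphic at $0$, and $h=A_0\,\Theta(A_0e^{-\Lambda})$. Thus $h$ is real on the positive axis, and is holomorphic with an asymptotic power series on a sector around it. It is therefore $C^\infty$ up to $0$, and $h\in\cS_{1,0}$. By Remark \ref{rem:one}, it remains to show that $h$ is arcwise balanced.

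Let $\gamma$ have leading exponent $\alpha$, and let $N>(k+1)\alpha$. Expanding the negative powers of $\gamma_N$, we get
\[
\Lambda\circ\gamma_N=p(t)+\mu\alpha\log t+g(t,u),\qquad0<p\in\cP,\quad g\in\cL_1 .
\]
Here $p$ does not depend on $u$, because all terms involving $u$ have exponent at least $N-(k+1)\alpha>0$. Put $a=A_0\circ\gamma_N$, which is lateral by Lemma \ref{lem:A}, and $\mm=t^{-\mu\alpha}e^{-p}$. Then
\[
w\circ\gamma_N=ae^{-g}\mm,\qquad h\circ\gamma_N=a\,\Theta(ae^{-g}\mm)\in\cE_1 .
\]
In the next formula, $w$, $\Lambda$ and $s=E_\phi=\chi(w)$ are evaluated at $\gamma_N$. By \eqref{eq:nabla} and $a=e^\Lambda w$,
\[
\nabla(h\circ\gamma_N)=p\,a\,w\,\Theta'(w)=p\,e^\Lambda w^2\Theta'(w)=p\,e^\Lambda\big(\rho'(s)V(s)-\rho(s)\big).
\]
For real $u$, the quantities $p$, $\Lambda$ and $s$ are real. So this germ is imaginary by \eqref{eq:rho}, and $h\circ\gamma_N$ is balanced.

Finally, $E_\phi=\rho^{-1}(he^{-\Lambda})$ is definable, and the last assertion follows from Lemma \ref{lem:inv}.
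\end{proof}

\subsection{Proof of the Main Theorem}\label{sub:proof}

Let $D$ be a transition map. Changing the transversals composes $D$ with analytic diffeomorphisms. Multiplying the vector field by a unit preserves $D$ or replaces it by its inverse. These operations do not affect definability.

At a saddle, we take the separatrices as axes and rescale. We may then assume that the vector field is
\begin{equation}\label{eq:saddle}
\dot x=x,\qquad\dot y=-\lambda y\,(1+b(x,y)),
\end{equation}
where $b$ is real, is holomorphic near the closed unit bidisc, and satisfies $b(0)=0$ and $|b|<1/3$. We may also assume that the trajectory through $(x,1)$ passes through $(1,D(x))$. We use Ilyashenko's theorem on hyperbolic saddles \cite{Ily84} (see also \cite[\S24]{IY} and \cite{KRS}).

\begin{fact}\label{fact:ily}
The germ $d(\zeta)=-\log D(e^{-\zeta})$ extends holomorphically to some $\Omega_R$. There are $c\in\R$, real polynomials $P_j$ and positive exponents $\nu_j\nearrow\infty$ such that, for each $N$, a partial sum of
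\[
\lambda\zeta+c+\sum_jP_j(\zeta)e^{-\nu_j\zeta}
\]
approximates $d$ up to $O(e^{-N\xi})$ on some $\Omega_{R_N}$.
\end{fact}

\subsubsection*{Non-resonant saddles}
By Sternberg's theorem \cite{Ste}, a non-resonant saddle is $C^\infty$ linearizable. So $D(x)=g_2(g_1(x)^\lambda)$ for two $C^\infty$ diffeomorphism germs $g_1,g_2$. Hence $D\in\cS_{1,0}$, and the $P_j$ are constant by uniqueness of asymptotic expansions on the real axis. With $Z$ as in Remark \ref{rem:one}, the function $e^{-d(Z(\zeta,u))}$ is holomorphic and satisfies (L2). So $D\circ\gamma_N$ is a real germ in $\cL_1$, and is balanced. By Remark \ref{rem:one}, $D\in\cA_{1,0}$.

\subsubsection*{Resonant saddles}
Let $\lambda=m/n$ with $m,n$ positive integers, and let $T(\zeta)=\zeta+2\pi i$. We recall the classical relation between $d$ and the holonomies.

On a horizontal strip, for large $\xi$, the continuation of $d$ is obtained as follows. Start at $(e^{-\zeta},1)$ and follow \eqref{eq:saddle} for the real time $\xi$, during which $|y|$ decreases exponentially. Then follow it for the time $i\theta$, which leads to $x=1$. Replacing $\zeta$ by $T(\zeta)$ keeps the starting point and adds the time $2\pi i$. Hence
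\[
d\circ T=G_2\circ d,
\]
where $G_2$ is the time $2\pi i$ map of $\{x=1\}$ in the chart $-\log y$. By \eqref{eq:saddle}, $G_2(\zeta)-\zeta-2\pi i\lambda$ is a holomorphic function of $e^{-\zeta}$ vanishing at $0$. Exchanging the roles of the axes gives $d^{-1}\circ T=G_1\circ d^{-1}$, where $G_1$ has the same form with $1/\lambda$ in place of $\lambda$. Both $G_1$ and $G_2$ commute with $T$, and
\[
d\circ(T^nG_1^{-m})=(G_2^nT^{-m})\circ d .
\]
The two maps in brackets are $\zeta+O(e^{-\zeta})$. They are the logarithmic lifts of holomorphic germs $\phi_1,\phi_2$ tangent to the identity, and $D\circ\phi_1=\phi_2\circ D$ on a sector around the positive axis. As the vector field is real, complex conjugation transforms $T$, $G_1$ and $G_2$ into their inverses. So $\phi_j^*=\phi_j^{-1}$.

If $\phi_2=\mathrm{id}$, then $d\circ T^n=T^m\circ d$. Hence $D(x^n)$ is single-valued, bounded and holomorphic on a punctured disc. It is thus analytic at $0$, and $D$ is definable.

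Otherwise, $\phi_1$ and $\phi_2$ are both reversible. Since $\im d-\lambda\theta\to0$, the map $D$ sends a thin sector around the positive axis into a sector on which $E_{\phi_2}$ is bounded and invariant. So $E_{\phi_2}\circ D$ is $\phi_1$-invariant. By Proposition \ref{prop:balance}, both $E_{\phi_2}$ and $E_{\phi_2}\circ D$ are definable. The germ $E_{\phi_2}$ is nonconstant, hence strictly monotone, and so $D=E_{\phi_2}^{-1}\circ(E_{\phi_2}\circ D)$ is definable.

\subsubsection*{Semi-hyperbolic singularities}
We first put the vector field in Dulac's prenormal form. Take the strong separatrix, which is analytic, as $x=0$, with the sector in $x>0$. Suppose $\dot x=x^j(a(y)+O(x))$ with $a(0)=0$. Replace $x$ by $x\exp(\beta(y)x^{j-1})$, where $\beta'=-a/(\dot y|_{x=0})$ is analytic. This increases $j$. The process stops, since the singularity has finite multiplicity. Now divide the vector field by a unit, linearize it on $x=0$ and rescale. We obtain
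\[
\dot x=x^{k+1},\qquad\dot y=-y+x\,b(x,y),
\]
where $k\ge1$ and $b$ is real and holomorphic near $\{0\}\times\{|y|\le2\}$. The sign of the linear term is forced by the existence of a hyperbolic sector in $x>0$. We may assume that this sector is adjacent to the positive $y$-axis.

With $z=1/(kx^k)$, the leaves satisfy $dy/dz=y-xb$. Let $\phi$ be the holonomy of $\{y=1\}$ along the loop $y=e^{is}$, $0\le s\le2\pi$, of the $y$-axis. Along the lifts of this loop, $dz/ds=i+O(x)$. Hence $\phi(x)=x-2\pi ix^{k+1}+\cdots$. Conjugation reverses the loop, so $\phi$ is reversible, and $z$ is the coordinate used to define $H_R$.

Fix a large $R$. Let $z_0$ correspond to a point of $H_R$, and put
\[
Q(z_0)=\{z:\ R-1<\re z<\re z_0+\tfrac12,\ |\im z|<4\pi\}.
\]
The solution with $y(z_0)=1$ is characterized by
\[
y(z)=e^{z-z_0}-\int_{z_0}^ze^{z-s}\,x(s)\,b(x(s),y(s))\,ds .
\]
Integrate first vertically and then horizontally. On $Q(z_0)$ we have $|e^{z-z_0}|<e^{1/2}<2$, and $\int|e^{z-s}||ds|$ is bounded by an absolute constant. Both $xb$ and its $y$-derivative are small for large $R$. So the right-hand side is a contraction on the holomorphic functions on $Q(z_0)$ bounded by $2$. The solution therefore exists on $Q(z_0)$, and $E(z_0)=y(R)$ is a bounded holomorphic function on $H_R$. For real $z_0$ it is, up to an additive constant, the transition map from $\{y=1\}$ to $\{z=R\}$.

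Suppose that the image $z_1$ of $z_0$ under $\phi$ also corresponds to a point of $H_R$. The lifted loop stays close to the segment $[z_0,z_0+2\pi i]$, and so it stays in $Q(z_0)$. Thus the solution above satisfies $y(z_1)=1$. By uniqueness, it agrees on $Q(z_0)\cap Q(z_1)$ with the solution attached to $z_1$, and $E(z_1)=E(z_0)$. So $E$ is $\phi$-invariant, and it is definable by Proposition \ref{prop:balance}. This completes the proof of the Main Theorem.\qed

\section{Applications to finiteness results}\label{sec:app}

Let $\mathcal H$ be the Hardy field of germs at $0^+$ definable in $\R_{\cA,\exp}$. Its positive germs tending to $0$ form a group under composition.

\begin{cor}
The group generated by all transition maps at elementary singularities and all increasing analytic diffeomorphism germs of $(\R,0)$ is contained in $\mathcal H$. After the change of variable $x\mapsto1/x$, the field $\mathcal H$ admits a truncation closed ordered differential field embedding into the field of transseries.
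\end{cor}

\begin{proof}
The first assertion follows from the Main Theorem. The Main Theorem of \cite{RSS24} provides such an embedding for every generalized quasianalytic class which contains the restricted exponential, whose supports lie in products of natural sets, and which is closed under truncation in each variable. The class $\cA$ has these properties, by Lemma \ref{lem:split} and the proof of Theorem \ref{thm:class}.
\end{proof}

\begin{cor}\label{cor:dulac}
Let $P$ be the first return map of a polycycle of a real analytic vector field with isolated singularities on a surface. Then $P\in\mathcal H$. In particular, either $P$ is the identity or $P$ has no fixed point in some interval $(0,\varepsilon)$.
\end{cor}

\begin{proof}
By desingularization \cite[\S24]{IY}, $P$ is conjugate, by a subanalytic germ, to a finite composition of analytic diffeomorphisms and transition maps at elementary singularities. So $P$ is definable, and $P(x)-x$ has constant sign near $0^+$.
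\end{proof}

The last assertion of Corollary \ref{cor:dulac} is the non-accumulation theorem of \cite{Eca,Ily91}, which implies that a polynomial planar vector field has finitely many limit cycles. The proof given here does not use these two monographs. O-minimality also gives bounds which remain uniform when the connections between the singularities are broken.

\begin{cor}\label{cor:uniform}
Let $D_1,\dots,D_l$ be transition maps at elementary singularities. There is $\varepsilon>0$ with the following property. For every globally subanalytic family $(Y_\nu)$ of subsets of $\R^{2l}$, the number of connected components of
\[
\{x\in(0,\varepsilon)^l:\ (x_1,\dots,x_l,D_1(x_1),\dots,D_l(x_l))\in Y_\nu\}
\]
is bounded independently of $\nu$. In particular, for globally subanalytic families of maps $g_{1,\nu},\dots,g_{l,\nu}$, not required to fix $0$, the number of isolated fixed points of
\[
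g_{l,\nu}\circ D_l\circ\dots\circ g_{1,\nu}\circ D_1
\]
is bounded independently of $\nu$, where each $D_j$ is restricted to $(0,\varepsilon)$.
\end{cor}

\begin{proof}
Choose $\varepsilon$ such that the $D_j$ are definable on $(0,\varepsilon)$. The sets in question then form definable families in an o-minimal structure.
\end{proof}

\begin{rem}
In Corollary \ref{cor:uniform} the singularities themselves are fixed. The Main Theorem says nothing about the dependence of a transition map on the parameters of an unfolding, so it does not give a uniform bound in Hilbert's 16th problem.
\end{rem}

\end{document}
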